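\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{lemma-restatement}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{construction}{Construction}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\norm}[1]{\| #1 \|}
\renewcommand{\vec}[1]{\mathbf{#1}}
\DeclareMathOperator*{\Exp}{\mathbb{E}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Out}{Out}

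\title{Small-Bias Sets from Arbitrary Generators:\\
Derandomizing the Alon-Roichman Theorem for Black-Box Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic construction of $\eps$-biased sets in a finite group $G$ that is specified only by an arbitrary list of $k$ generators. The set consists of the values of a fixed list of words, computed by a straight-line program that uses no structural information about $G$. For all solvable groups, and for all matrix groups of bounded dimension over finite fields, the size and running time are $\poly(k,\log|G|,\eps^{-1})$. For all finite groups they are $|G|^{o(1)}\,\poly(k,\eps^{-1})$, and if Babai's conjecture on the diameter of simple groups holds they are $(\log|G|)^{O(\log\log|G|)}\,\poly(k,\eps^{-1})$. The main step is to show that one explicit set of words, consisting of powers of Schreier generators, has polylogarithmic diameter in every solvable group, whatever generators are substituted into it.
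\end{abstract}

\section{Introduction}

A multiset $S$ of elements of a finite group $G$ is \emph{$\eps$-biased} if
\[
\Bigl\| \Exp_{s\in S}\rho(s) \Bigr\| \le \eps
\]
for every nontrivial irreducible unitary representation $\rho$, the norm being the operator norm. Over $\Z_2^n$ these are the sample spaces of Naor and Naor~\cite{NN}. In general they are the generating sets that make the Cayley graph of $G$ an expander. Alon and Roichman~\cite{AR} proved that $O(\eps^{-2}\log|G|)$ random elements are likely to be $\eps$-biased. Chen, Moore, and Russell~\cite{CMR} set the goal of constructing such sets explicitly, with size polynomial in $\log|G|$ and $\eps^{-1}$.

This goal has been reached when the structure of $G$ is accessible. The constructions of~\cite{CMR} cover direct products of small groups, and solvable groups whose derived factors have bounded exponent, given coordinates along the derived series. Arvind, Mukhopadhyay, Nimbhorkar, and Vasudev~\cite{AMNV} treat permutation groups, for which subgroup chains can be computed deterministically. Jalan and Moshkovitz~\cite{JM} treat abelian groups. Once the bias is a constant, Jeronimo, Mittal, Roy, and Wigderson~\cite{JMRW} reduce it to $\eps$ at the nearly optimal cost $\eps^{-2-o(1)}$. For an arbitrary group, the fastest deterministic method we know of is that of Wigderson and Xiao~\cite{WX}, which takes time $\poly(|G|)$.

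A large group is usually given by a list of generators and a way to multiply, as in the \emph{black-box} model of Babai and Szemer\'edi~\cite{BSz}. Here Babai's algorithm~\cite{Babai} produces nearly uniform elements, and therefore small-bias sets, in randomized polynomial time. We study how to do without the randomness. Our construction is oblivious: it writes down words in $k$ letters before seeing the group, and the same words serve for every generating $k$-tuple. Chapman, Dinur, and Lubotzky~\cite{CDL} found universal words of this kind for the weaker task of placing a constant fraction of the values outside each proper subgroup.

\paragraph{Solvable groups and matrix groups}
We construct $\poly(k,\log|G|,\eps^{-1})$ words, in polynomial time, that are $\eps$-biased in every solvable group of at most the given order. There is no restriction on the exponent or the derived length, and no normal subgroup is ever computed. The same holds for all subgroups of $\GL_d(\mathbb{F}_q)$, with a polynomial that depends on $d$ but not on $q$. See Theorem~\ref{thm:poly}.

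\paragraph{Arbitrary finite groups}
For general $G$ the cost is governed by the diameters of the nonabelian composition factors. This gives a deterministic construction in time $|G|^{o(1)}$ for all finite groups, and in time quasipolynomial in $\log|G|$ when the composition factors of Lie type have bounded rank. Under Babai's conjecture~\cite{BSe} it is quasipolynomial for all finite groups. See Theorem~\ref{thm:all}. We do not obtain polynomial time for all groups, and our sets are larger than the $O(\eps^{-2}\log|G|)$ achieved by random ones.

\paragraph{Diameters and local homomorphisms}
By derandomized squaring~\cite{RV,CMR}, it is enough to find words whose values give $G$ small diameter. The closest earlier work is that of Eberhard, Maini, Sabatini, and Tracey~\cite{EMST}, who bound the diameter of a finite group in terms of its composition factors and the largest exponent of a normal abelian section. When that exponent is small, their bound already suffices for solvable groups. When it is large, the diameter can be exponential in $\log|G|$, and long words are needed.

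A cyclic group calls for powers of a generator, and a dihedral group for powers of a product of two reflections. More generally, abelian quotients of subgroups of small index obstruct expansion, as Lubotzky and Weiss observed~\cite{LW}. We therefore take powers of explicit generators for all subgroups of small index in the free group. We then show that this repairs \emph{every} abelian layer of $G$, however deep, although we never produce explicit elements of that layer. The proof first shows that the short relations among our words define a finite group. It then shows that a layer of large diameter would let this finite group act on a vector space with a nonzero translation.

\section{An explicit set of words}
\label{sec:words}

Let $F_k$ be the free group on $s_1,\dots,s_k$. A \emph{program} is a sequence of words in $F_k$, each of which is $1$, a letter $s_i$, the inverse of an earlier word, or the product of two earlier words. We store only the instructions, since the words may be exponentially long. Given $\vec g\in G^k$, the values $w(\vec g)$ are computed with one group operation per word. Throughout, $L\ge2$ is an integer with $|G|\le 2^L$, and logarithms are binary.

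\begin{definition}
A multiset $S$ of words is \emph{universally $\eps$-biased} for a class of groups if $S(\vec g)$ is $\eps$-biased in $G$ for every $G$ in the class and every $\vec g\in G^k$ that generates $G$. To \emph{construct} $S$ is to output, deterministically, a program with the words of $S$ marked.
\end{definition}

\begin{definition}
A group is \emph{semisimple} if it is a direct product of nonabelian simple groups. The \emph{nonsolvable length} of $G$ is the least number of semisimple factors in a normal series whose factors are all solvable or semisimple. For $\nu\ge5$, let $\mathcal C_\nu$ be the class of finite groups that have nonsolvable length at most $\nu$ and no section isomorphic to $\Alt(\nu)$.
\end{definition}

Every solvable group lies in $\mathcal C_5$. By the theorem of Larsen and Pink~\cite{LP}, a finite subgroup of $\GL_d$ over any field has a normal series consisting of a top factor of order bounded in terms of $d$, a product of simple groups of Lie type, and a solvable group. Applying this to the group and to its subgroups shows that it lies in $\mathcal C_\nu$ for some $\nu=\nu(d)$.

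\begin{theorem}
\label{thm:poly}
Fix $\nu\ge 5$. Given $k$, $L$, and $\eps$, one can construct in time $\poly(k,L,\eps^{-1})$ a multiset that is universally $\eps$-biased for the groups in $\mathcal C_\nu$ of order at most $2^L$.
\end{theorem}

By the \emph{worst diameter} of a group we mean the largest diameter of its connected undirected Cayley graphs. Babai's conjecture asserts that it is $(\log|T|)^{O(1)}$ for every nonabelian simple group $T$.

\begin{theorem}
\label{thm:all}
Given $k$, $L$, and $\eps$, one can construct a multiset that is universally $\eps$-biased
\begin{enumerate}
\item[(a)] for all groups of order at most $2^L$ whose nonabelian composition factors have worst diameter at most a given $\beta\ge1$, in time $(\beta L)^{O(\log L)}\,\poly(k,\eps^{-1})$;
\item[(b)] for all groups of order at most $2^L$, in time $2^{\eta L}\,\poly(k,\eps^{-1})$, for any fixed $\eta>0$.
\end{enumerate}
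\end{theorem}

We use derandomized squaring twice, in the following form. It is due to~\cite{RV,CMR}; Appendix~\ref{app:squaring} contains a proof.

\begin{lemma}
\label{lem:amplify}
Given a program $W$ and $\kappa,\eps\in(0,1]$, one can construct in time $\poly(|W|,\kappa^{-1},\eps^{-1})$ a multiset $S$, whose size is a power of $4$, with the following property. If $\rho$ is a finite-dimensional unitary representation of $F_k$ in which every unit vector $v$ satisfies $\norm{\rho(w)v-v}\ge\kappa$ for some $w\in W$, then $\norm{\Exp_{s\in S}\rho(s)}\le\eps$.
\end{lemma}

\begin{construction}
\label{cons:W}
Given $k$, $L$, and $n$, apply Lemma~\ref{lem:amplify} to the letters $s_1,\dots,s_k$ with $\kappa=n^{-2}$ and $\eps=1/(2n)$. Let $T$ be the result together with the word $1$, and put
\[
U=\{\, t\,s_i\,t'^{-1} \mid t,t'\in T,\ 1\le i\le k \,\}\, .
\]
Compute $u^{2^j}$ for all $u\in U$ and $0\le j\le L$ by repeated squaring. Let $W=W(k,L,n)$ consist of \emph{all} the words of this program, intermediate ones included, and their inverses.
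\end{construction}

Thus $W$ is itself a program, and it is constructed in time $\poly(k,L,n)$.

\begin{lemma}
\label{lem:schreier}
Every subgroup $K\le F_k$ of index at most $n$ is generated by $K\cap U$.
\end{lemma}

\begin{proof}
Let $F_k$ act on the $m\le n$ right cosets of $K$, and let $\rho$ be the representation on functions of sum zero. A unit vector $v$ has a coordinate of absolute value at least $m^{-1/2}$. As its sum is zero, it has two coordinates that differ by at least this much. They are joined by a path of fewer than $m$ letters, so some letter moves $v$ by at least $n^{-2}$.

By Lemma~\ref{lem:amplify}, every entry of the averaged permutation matrix is at least $1/m-1/(2n)>0$. Hence $T$ contains a right transversal for $K$ that includes $1$. Schreier's lemma says that $K$ is generated by the words $t s_i t'^{-1}\in K$ with $t,t'$ in this transversal.
\end{proof}

It remains to show that $W(\vec g)$ gives $G$ small diameter for a suitable $n$.

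\section{Local homomorphisms}
\label{sec:local}

Fix $G$, a generating tuple $\vec g$, and $W=W(k,L,n)$, which we identify with its set of values in $G$. Let $|g|$ be the least number of elements of $W$ whose product is $g$. Put $B(r)=\{g : |g|\le r\}$ and $\diam G=\max_g|g|$. We measure quotients of $G$ using the image of $W$. Our conventions are $x^g=g^{-1}xg$ and $[x,y]=x^{-1}y^{-1}xy$, so that
\begin{equation}
\label{eq:comm}
[xy,z]=[x,z]^y\,[y,z]\, ,\qquad [x,yz]=[x,z]\,[x,y]^z\, .
\end{equation}
Groups act on the right.

\begin{definition}
The integer $n$ is \emph{sufficient} for $G$ if the following holds. Let $H$ be any finite group whose nonabelian composition factors occur among those of $G$, and let $V\neq0$ be a representation of $H$ over $\Q$ of dimension at most $L$. Then some subgroup of $H$ of index at most $n$ fixes a nonzero vector of $V$.
\end{definition}

If $n$ is sufficient for $G$, it is sufficient for the quotients of $G$. The next lemma is proved in Appendix~\ref{app:fixed}.

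\begin{lemma}
\label{lem:fixed}
Some $n=L^{O(\log L)}$ is sufficient for all groups. For each fixed $\nu\ge5$, some $n=L^{O(1)}$ is sufficient for all groups with no section isomorphic to $\Alt(\nu)$.
\end{lemma}

We also need the doubling argument of~\cite{BSz}. Its use for finding short generators of derived subgroups goes back to Milnor~\cite{Milnor}; see also~\cite{Wilson,EMST}.

\begin{lemma}
\label{lem:cube}
For every $X\subseteq G$ there is a set $Y$ of at most $L$ elements, each of the form $x^g$ with $x\in X$ and $|g|\le L$, such that every element of $X\cup\{y^w \mid y\in Y,\ w\in W\}$ is a product of at most $2L$ elements of $Y\cup Y^{-1}$. In particular, $Y$ generates the normal closure of $X$.
\end{lemma}

\begin{proof}
Having chosen $y_1,\dots,y_j$, let $C=\{y_1^{e_1}\cdots y_j^{e_j} \mid e_i\in\{0,1\}\}$. If some element of $X$, or some $y_i^w$, lies outside $C^{-1}C$, take it as $y_{j+1}$. Then $C$ and $Cy_{j+1}$ are disjoint, so $|C|$ doubles. The process stops within $L$ steps, and each step increases the longest conjugator by at most one.
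\end{proof}

In the rest of this section and in the next, we assume that $n$ is sufficient for $G$, that $N\ne1$ is a solvable normal subgroup, and that $\diam G/N\le\Delta$ for an integer $\Delta\ge1$. Let
\[
N=N_0>N_1>\dots>N_\ell=1
\]
be the derived series. Glasby~\cite{Glasby} proved that $\ell\le3\log L+9$, so $4^\ell=O(L^6)$.

Let $X_0=N\cap B(2\Delta+1)$, which generates $N$ by Schreier's lemma. Obtain $Y_i$ from $X_i$ by Lemma~\ref{lem:cube}, and let $X_{i+1}=\{[y,y'] \mid y,y'\in Y_i\}$. Then $Y_i$ generates $N_i$, and its elements have length at most $\lambda_i$, where $\lambda_0=2\Delta+1+2L$ and $\lambda_{i+1}=4\lambda_i+2L$. Put
\[
\lambda=\lambda_\ell=L^{O(1)}\Delta \qquad\text{and}\qquad r_0=2L\lambda\, .
\]

\begin{definition}
A map $\phi$ from a set $K\subseteq B(r)$ to a group is a \emph{local homomorphism of radius $r$} if $gh\in K$ and $\phi(gh)=\phi(g)\phi(h)$ whenever $g,h\in K$ and $|g|+|h|\le r$. Unless stated otherwise, $K=B(r)$.
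\end{definition}

A local homomorphism respects the relations of $G$ of length at most $r$, but it need not extend to $G$. Nevertheless, it cannot generate an infinite group.

\begin{proposition}
\label{prop:finite}
Let $\phi$ be a local homomorphism of radius $r_0$. Put $\Gamma=\langle\phi(W)\rangle$ and $\Gamma_i=\langle\phi(Y_i)\rangle$. Then each $\Gamma_i$ is normal in $\Gamma$, we have $\Gamma_{i+1}=[\Gamma_i,\Gamma_i]$, and $\Gamma$ is finite.
\end{proposition}

\begin{proof}
The products in Lemma~\ref{lem:cube} have total length at most $2L\lambda=r_0$, so $\phi$ respects them. Hence $\Gamma_i$ is normal, and it is the normal closure of $\phi(X_i)$. It follows that $\Gamma_{i+1}=[\Gamma_i,\Gamma_i]$. Also $\Gamma_\ell=1$.

Choose representatives $t_\alpha\in B(\Delta)$ for the cosets $\alpha\in G/N$, with $1$ representing $N$. For $w\in W$ we have $t_\alpha w t_{\alpha w}^{-1}\in X_0$, so $\phi(t_\alpha)\phi(w)\equiv\phi(t_{\alpha w})$ modulo $\Gamma_0$. Thus $\alpha\mapsto\phi(t_\alpha)\Gamma_0$ is a homomorphism from $G/N$ onto $\Gamma/\Gamma_0$.

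Next define a homomorphism $\psi:F_k\to\Gamma$ by $\psi(s_i)=\phi(s_i(\vec g))$. Induction along the program gives $\psi(w)=\phi(w(\vec g))$ for all $w\in W$, so $\psi$ is onto. Let $u\in U$, and let $m\le2^L$ be the order of $u(\vec g)$. The binary expansion of $m$ expresses $1=u(\vec g)^m$ as a product of at most $L+1$ elements $u(\vec g)^{2^j}$ of $W$. Since $\phi$ respects this relation, $\psi(u)^m=1$. By Lemma~\ref{lem:schreier},
\begin{equation}
\label{eq:torsion}
\text{every subgroup of $\Gamma$ of index at most $n$ is generated by elements of finite order.}
\end{equation}

Suppose $\Gamma$ is infinite, and take the least $i$ for which $\Gamma_i/\Gamma_{i+1}$ is infinite. Then $H=\Gamma/\Gamma_i$ is finite, and its nonabelian composition factors occur in $G/N$. It acts by conjugation on $V=\Hom(\Gamma_i,\Q)$. This space is nonzero, and its dimension is at most $|Y_i|\le L$.

Since $n$ is sufficient, some subgroup $K$ with $\Gamma_i\le K\le\Gamma$ and $|\Gamma:K|\le n$ fixes a nonzero $f\in V$. Compose the transfer $K\to\Gamma_i/\Gamma_{i+1}$ with $f$. The result is a homomorphism $K\to\Q$ whose restriction to $\Gamma_i$ is $|K:\Gamma_i|\,f\neq0$. This contradicts~\eqref{eq:torsion}.
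\end{proof}

We will apply this to local homomorphisms defined on a stabilizer.

\begin{corollary}
\label{cor:stabilizer}
Let $r=r_0+4\delta$, and let $B(r)$ act on a set $\Omega$ through a local homomorphism of radius $r$. Suppose $\omega\in\Omega$, and every point of $\Omega$ has the form $\omega t$ with $|t|\le\delta$. Let $\phi$ be a local homomorphism of radius $r$ from $K=\{g\in B(r) \mid \omega g=\omega\}$ to a group $\Lambda$. Then $\phi(x)$ has finite order for every $x\in K\cap B(r_0)$.
\end{corollary}

\begin{proof}
For $\alpha\in\Omega$ choose $t_\alpha\in B(\delta)$ with $\omega t_\alpha=\alpha$, taking $t_\omega=1$. For $g\in B(r_0)$, the element $g_\alpha=t_\alpha g\,t_{\alpha g}^{-1}$ lies in $K$ and has length at most $|g|+2\delta$. Let $\Phi(g)$ be the permutation
\[
(a,\alpha)\mapsto(a\,\phi(g_\alpha),\ \alpha g)
\]
of $\Lambda\times\Omega$. Since $(gh)_\alpha=g_\alpha h_{\alpha g}$, the map $\Phi$ is a local homomorphism of radius $r_0$. By Proposition~\ref{prop:finite}, $\Phi(x)$ has finite order. It acts on $\Lambda\times\{\omega\}$ as multiplication by $\phi(x)$.
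\end{proof}

\section{Solvable normal subgroups}
\label{sec:solvable}

We keep the notation of Section~\ref{sec:local} and prove the following.

\begin{theorem}
\label{thm:relative}
If $n$ is sufficient for $G$, if $N$ is a solvable normal subgroup, and if $\diam G/N\le\Delta$ with $\Delta\ge1$, then $\diam G\le L^{O(1)}\Delta$. The implied constant is absolute.
\end{theorem}

There may be about $\log L$ abelian layers, so we can afford to lose only a constant factor in each. Rather than track diameters, we track characters that are close to trivial on a large ball.

\begin{definition}
A homomorphism $\theta:N_i\to\R/\Z$ is \emph{$R$-flat} if, for every $x\in N_i\cap B(R)$, the value $\theta(x)$ has a representative $f(x)\in[-1/4,1/4]$.
\end{definition}

In this case $f(xy)=f(x)+f(y)$ whenever $x,y,xy\in N_i\cap B(R)$, because the two sides differ by an integer of absolute value at most $3/4$. Set
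\[
r_1=r_0+4L\, ,\qquad r=100\,r_1\, ,\qquad R_0=14L^2r=L^{O(1)}\Delta\, .
\]

We first show that the short conjugates of a flat character fit into a linear action of small dimension. This is the rank stabilization argument of linear systems theory~\cite{HK}.

\begin{lemma}
\label{lem:realize}
Let $A=N_i$ and let $\theta:A\to\R/\Z$ be $R_0$-flat. There are a complex vector space $E$ of dimension at most $L$, a map $e:A\cap B(3r)\to E$, and a local homomorphism $\rho:B(r)\to\GL(E)$ of radius $r$, such that:
\begin{enumerate}
\item[(i)] $e(x)$ depends only on $x$ modulo $[A,A]$, and it determines $\theta(x)$;
\item[(ii)] $e(xy)=e(x)+e(y)$ for $x,y\in A\cap B(r)$;
\item[(iii)] $e(x^g)=e(x)\rho(g)$ for $x\in A\cap B(r)$ and $g\in B(r)$;
\item[(iv)] $\rho(x)=1$ for $x\in A\cap B(r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $0\le j\le L+1$, put $p_j=(2j+1)r$ and $q_j=jr$. Consider the matrix with entries $f(x^h)$, whose rows are indexed by $x\in A\cap B(p_j)$ and whose columns are indexed by $h\in B(q_j)$.

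Apply Lemma~\ref{lem:cube} to $A\cap B(p_j)$. Each row index $x$ is a product of at most $2L$ elements of $Y\cup Y^{-1}$. After conjugation by $h$ these factors have total length at most $2L(p_j+2L+2q_j)\le R_0$. So every row is a linear combination of the at most $L$ functions $h\mapsto f(y^h)$ with $y\in Y$, and the rank is at most $L$.

The matrices are nested, so two consecutive ones have the same rank. Let the smaller have parameters $(p,q)$, so that the larger has parameters $(p+2r,q+r)$. Let $e(x)$ be the row of $x$ in the larger matrix, and let $E$ be the complex span of these rows. Equality of the ranks has two consequences:
\begin{itemize}
\item the rows $e(x)$ with $|x|\le p$ span $E$;
\item an element of $E$ is determined by its entries in the columns $B(q)$.
\end{itemize}
Properties (i) and (ii) hold because they hold entrywise, and $f(x)$ is the entry in column $1$.

For $|g|\le r$ and $v\in E$, define $v\rho(g)$ to be the element of $E$ whose entry in each column $h\in B(q)$ is $v(gh)$. It is unique if it exists. For $v=e(x)$ with $|x|\le p$ it exists, being $e(x^g)$, and so it exists for all $v$ by linearity. Comparing entries on $B(q)$ gives
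\[
e(x)\rho(g)=e(x^g)\qquad\text{whenever } x,\ x^g\in A\cap B(p+2r)\, .
\]
This proves (iii). It also shows that $e(x)\rho(g)\rho(g')=e(x^{gg'})=e(x)\rho(gg')$ for $|x|\le p$ and $|g|+|g'|\le r$. Hence $\rho$ is multiplicative on such pairs. As $\rho(1)=1$ and $W$ is symmetric, its values are invertible. Finally, (iv) follows from (i), since conjugation by $A$ is trivial modulo $[A,A]$.
\end{proof}

The next lemma is the central step. Its radius $R_0$ is the same for every layer.

\begin{lemma}
\label{lem:invariant}
Let $\theta:N_i\to\R/\Z$ be $R_0$-flat. If $i=0$, then $\theta=0$. If $i\ge1$, then $\theta$ is invariant under conjugation by $N_{i-1}$.
\end{lemma}

\begin{proof}
For $i=0$, apply Corollary~\ref{cor:stabilizer} with $\Omega=G/N$, $\delta=\Delta$, and $\phi=f$. As $\R$ is torsion-free, $f$ vanishes on $Y_0$, which generates $N$.

Let $i\ge1$, and write $M=N_{i-1}$ and $A=N_i=[M,M]$. Take $E$, $e$, and $\rho$ from Lemma~\ref{lem:realize}, and apply Proposition~\ref{prop:finite} to $\rho$. By (iv) we have $\Gamma_i=1$, so $\Gamma_{i-1}$ is a finite abelian normal subgroup of $\Gamma$. Therefore $E=\bigoplus_\chi E_\chi$ is the sum of the eigenspaces of $\Gamma_{i-1}$, and $\Gamma$ permutes them. Let $e_\chi$ denote the component of $e$ in $E_\chi$.

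Fix a nontrivial $\chi$ with $E_\chi\ne0$. Choose $b\in Y_{i-1}$ such that $\rho(b)$ acts on $E_\chi$ as a scalar $\zeta\ne1$. Let $K$ be the set of $g\in B(r_1)$ for which $\rho(g)$ preserves $E_\chi$. An operator in $\Gamma$ that preserves $E_\chi$ also preserves the sum of the other eigenspaces, so (iii) holds for it with $e_\chi$ in place of $e$. Since $[g,b]\in M$ and $[[g,b],b]\in A$, we may define
\[
c(g)=e_\chi\bigl([[g,b],b]\bigr)\qquad\text{for } g\in K\, .
\]
We claim that
\begin{equation}
\label{eq:cocycle}
c(gh)=c(g)\rho(h)+c(h)\qquad\text{for } g,h\in K \text{ with } |g|+|h|\le r_1\, .
\end{equation}
Every element to which we apply $e$ or $\rho$ below is written as a product of at most $100$ elements of $B(r_1)$, so Lemma~\ref{lem:realize} is always applicable.

Put $y=[g,b]$, $y'=hbh^{-1}b^{-1}$, and $y''=[h,b]$. All three lie in $M$. They fix $E_\chi$ pointwise, because $\rho(b)$ is a scalar there. By~\eqref{eq:comm} we have $[gh,b]=y^hy''$, and
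\[
[y^hy'',b]=[y^h,b]^{y''}\,[y'',b]\, ,\qquad
[y^h,b]=[y,y'b]^h=\bigl([y,b]\,[y,y']^b\bigr)^h\, .
\]
Applying $e_\chi$ gives
\[
c(gh)=\bigl(c(g)+\zeta\,e_\chi([y,y'])\bigr)\rho(h)+c(h)\, .
\]
To evaluate the extra term, let $z=[y,b]$ and $z'=[y',b]$, which lie in $A$. By~\eqref{eq:comm} again,
\[
[y,y']^b=[yz,y'z']\equiv[y,y']\,[z,y']\,[y,z'] \pmod{[A,A]}\, .
\]
Now $[z,y']=z^{-1}z^{y'}$ and $[y,z']=(z'^{\,y})^{-1}z'$. Since $y$ and $y'$ fix $E_\chi$ pointwise, $e_\chi$ vanishes on both. Hence $\zeta\,e_\chi([y,y'])=e_\chi([y,y'])$, and so $e_\chi([y,y'])=0$. This proves~\eqref{eq:cocycle}.

By~\eqref{eq:cocycle}, sending $g\in K$ to the affine map $v\mapsto v\rho(g)+c(g)$ of $E_\chi$ is a local homomorphism of radius $r_1$. The orbit $\Omega$ of $E_\chi$ consists of at most $L$ eigenspaces, so Corollary~\ref{cor:stabilizer} applies with $\delta=L$. An element $x\in Y_i$ has $\rho(x)=1$, and therefore acts as the translation by
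\[
c(x)=(\zeta-1)^2\,e_\chi(x)\, .
\]
This translation has finite order, so $e_\chi(x)=0$.

As $\chi$ was an arbitrary nontrivial character, $e(x)$ is fixed by $\Gamma_{i-1}$. By (i) and (iii), $\theta(x^b)=\theta(x)$ for all $x\in Y_i$ and all $b\in Y_{i-1}$. These sets generate $A$ and $M$, which completes the proof.
\end{proof}

\begin{lemma}
\label{lem:noflat}
Let $R_i=4^iR_0$. The only $R_i$-flat homomorphism $N_i\to\R/\Z$ is zero.
\end{lemma}

\begin{proof}
We use induction on $i$, the case $i=0$ being part of Lemma~\ref{lem:invariant}. Let $i\ge1$ and let $\theta$ be $R_i$-flat. By the same lemma, $\theta$ is $N_{i-1}$-invariant. So for each $b\in Y_{i-1}$ the map $a\mapsto\theta([a,b])$ is a homomorphism on $N_{i-1}$, by~\eqref{eq:comm}. It is $R_{i-1}$-flat, since $|a|\le R_{i-1}$ implies $|[a,b]|\le 2R_{i-1}+2\lambda\le R_i$. Therefore it is zero.

Thus $\theta$ vanishes on $X_i$, and by invariance on the normal closure of $X_i$ in $N_{i-1}$. This normal closure is $N_i$.
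\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:relative}]
We may assume $N\ne1$. Fix $i<\ell$, and obtain $Y\subseteq N_i\cap B(R_i+2L)$ by applying Lemma~\ref{lem:cube} to $N_i\cap B(R_i)$. Let $\theta$ be a nonzero character of the abelian group $\bar A=N_i/N_{i+1}$. By Lemma~\ref{lem:noflat}, some $x\in N_i\cap B(R_i)$ has $\theta(x)$ at distance more than $1/4$ from $0$. So some $y\in Y$ has $\theta(y)$ at distance more than $1/(8L)$ from $0$.

Consider the walk on $\bar A$ that stays put with probability $1/2$, and otherwise multiplies by $y^{\pm1}$ for a uniform $y\in Y$ and a uniform sign. As $1-\cos2\pi t\ge8t^2$ for $|t|\le1/2$, its nontrivial eigenvalues lie in $[0,\,1-1/(16L^3)]$. After $16L^4$ steps they are at most $e^{-L}<1/|\bar A|$, so every element has positive probability. Hence every coset of $N_{i+1}$ in $N_i$ contains an element of length at most $16L^4(R_i+2L)$. Summing over the layers,
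\[
\diam G\le\Delta+\sum_{i<\ell}16L^4\,(4^iR_0+2L)=L^{O(1)}\Delta\, . \qedhere
\]
\end{proof}

\section{Semisimple layers and arbitrary groups}
\label{sec:general}

Semisimple layers need no long words. The following argument is due to Babai and Seress~\cite{BSe}.

\begin{lemma}
\label{lem:semisimple}
Let $N=T_1\times\dots\times T_m$ be a semisimple normal subgroup of $G$, whose simple factors have worst diameter at most $\beta$. If $\diam G/N\le\Delta$ with $\Delta\ge1$, then $\diam G=O(m^3\beta^2\Delta)$.
\end{lemma}

\begin{proof}
The set $N\cap B(2\Delta+1)$ generates $N$. It suffices to show that $N$ has diameter $O(m^3\beta^2)$ with respect to this set, and we measure lengths accordingly. The case $m=1$ is immediate, so let $m\ge2$ and fix $i$.

For $j\ne i$, the kernel of the projection onto $T_j$ has Schreier generators of length at most $2\beta+1$. One of them has nontrivial $i$th coordinate. If $x$ and $y$ have nontrivial $i$th coordinates, then so does $[x,y^g]$ for some $g$ of length at most $\beta$, because $T_i$ is nonabelian and simple. This commutator is trivial in every coordinate where $x$ or $y$ is trivial.

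A balanced tree of such commutators, of depth at most $\lceil\log m\rceil$, therefore gives a nontrivial element of $T_i$ of length $O(m^2\beta)$. Its conjugates by words of length at most $\beta$ form a conjugacy class of $T_i$, which generates $T_i$. So every element of $T_i$ has length $O(m^2\beta^2)$. Now sum over $i$.
\end{proof}

\begin{theorem}
\label{thm:diameter}
Let $n$ be sufficient for $G$. Suppose $G$ has a normal series whose factors are solvable or semisimple, with $h$ semisimple factors, and that the simple groups in the $j$th of these have worst diameter at most $\beta_j$. Then
\[
\diam G\le L^{O(h+1)}\prod_{j=1}^h\beta_j^2\, .
\]
Moreover, every group of order at most $2^L$ has such a series with $h\le1+\log L$.
\end{theorem}

\begin{proof}
Merge adjacent solvable factors, leaving at most $h+1$ of them. Starting from the trivial quotient, apply Theorem~\ref{thm:relative} or Lemma~\ref{lem:semisimple} to each successive quotient of $G$. This gives the bound.

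For the last statement, let $R$ be the solvable radical of $G$. The socle $P/R$ of $G/R$ is a product of some number $m$ of nonabelian simple groups. The group $G/P$ permutes these factors. The kernel of this action is solvable, since outer automorphism groups of finite simple groups are solvable. So the nonabelian composition factors of $G/P$ are those of a subgroup of $\Sym(m)$.

If $G$ is not solvable then $m\ge1$. Every nonabelian simple group has order divisible by $4$, and $2^m\nmid m!$, so $G/P$ has fewer than $m/2$ nonabelian composition factors. Thus passing from $G$ to $G/P$ at least halves their number, which is initially at most $L$. Now iterate.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:poly} and~\ref{thm:all}]
Suppose that $n$ is sufficient for every group $G$ in the class considered, and that $D\ge1$ bounds $\diam G$ for all these groups and all generating tuples. Let $\rho$ be a nontrivial irreducible representation of $G$ and let $v$ be a unit vector. Since $\Exp_{g}\norm{\rho(g)v-v}^2=2$, some $g$ moves $v$ by at least $1$. Hence some $w\in W$ moves $v$ by at least $1/D$. Applying Lemma~\ref{lem:amplify} to $W$ with $\kappa=1/D$ therefore gives a universally $\eps$-biased multiset, in time $\poly(k,L,n,D,\eps^{-1})$. It remains to supply $n$ and $D$.

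For $\mathcal C_\nu$, Lemma~\ref{lem:fixed} gives $n=L^{O(1)}$. A nonabelian simple group with no section $\Alt(\nu)$ has bounded order, or is of Lie type of bounded rank. By the theorem of Breuillard, Green, and Tao~\cite{BGT} and Pyber and Szab\'o~\cite{PS}, its worst diameter is polynomial in the logarithm of its order. Theorem~\ref{thm:diameter} with $h\le\nu$ gives $D=L^{O(1)}$, proving Theorem~\ref{thm:poly}.

For Theorem~\ref{thm:all} take $n=L^{O(\log L)}$ and $h\le1+\log L$. In case (a) we obtain $D=(\beta L)^{O(\log L)}$. For (b), Breuillard and Tointon~\cite{BT} proved that for each $\gamma>0$ there is a constant $C_\gamma$ such that every nonabelian simple group $T$ has worst diameter at most $C_\gamma|T|^\gamma$. Taking the largest simple factor of each semisimple layer, we get $\prod_j\beta_j\le C_\gamma^h\,2^{\gamma L}$. Hence $D\le L^{O(\log L)}\,2^{2\gamma L}$, and we choose $\gamma$ small in terms of $\eta$.
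\end{proof}

\paragraph{Remarks}
Helfgott and Seress~\cite{HS} proved that $\Alt(m)$ has worst diameter $\exp((\log m)^{O(1)})$. So Theorem~\ref{thm:all}(a) gives time $\exp((\log L)^{O(1)})\,\poly(k,\eps^{-1})$ unconditionally for all groups whose composition factors of Lie type have bounded rank.

The amplification of~\cite{JMRW} is also oblivious. Applying it to our sets of constant bias makes the dependence of the size on $\eps$ equal to $\eps^{-2-o(1)}$ in both theorems.

Theorem~\ref{thm:poly} also gives a polynomial-time black-box sampler for $\mathcal C_\nu$ that uses few random bits. Take $\eps=1/(kL)$, and multiply $\lceil (L+\log\delta^{-1})/\log(kL)\rceil$ independent elements of $S(\vec g)$. Every element of $G$ then has probability $(1\pm\delta)/|G|$, and the number of random bits is $O(L+\log(k/\delta))$.

\appendix

\section{Derandomized squaring for words}
\label{app:squaring}

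\begin{proof}[Proof of Lemma~\ref{lem:amplify}]
Let $m$ be the least power of $4$ with $m\ge4|W|$. Begin with the multiset $S$ of size $m$ consisting of the words of $W$, their inverses, and copies of $1$. Then
\[
\Exp_{s\in S}\rho(s)=1-\frac1m\sum_{w\in W}(1-\rho(w))^\dagger(1-\rho(w))
\]
is Hermitian, with spectrum in $[0,1-\kappa^2/m]$. So its norm is at most $b=1-\kappa^2/m$.

On any square number of vertices, the Margulis--Gabber--Galil graph is an explicit $8$-regular multigraph whose nontrivial normalized eigenvalues have absolute value at most $5\sqrt2/8$~\cite[Section~8]{HLW}. Given $\mu>0$, a suitable even power of it has nontrivial eigenvalues at most $\mu$, and its degree is a power of $4$ bounded by $\poly(\mu^{-1})$. Place this graph on $S$, and replace $S$ by the products $st$ along its directed edges.

The normalized adjacency matrix has the form $(1-\mu)J+\mu C$, where $J$ is the averaging matrix and $\norm{C}\le1$. Let $P$ be the block diagonal unitary with blocks $\rho(s)$. The new average is the compression of $P\bigl(((1-\mu)J+\mu C)\otimes1\bigr)P$ to the constant functions. So its norm is at most $(1-\mu)b^2+\mu$, and we take this as the new value of $b$.

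While $b\ge1/10$, use $\mu=1/20$. Each step multiplies $|S|$ by a constant, and multiplies $1-b$ by $0.95(1+b)>1.04$. This phase takes $O(\log(m/\kappa))$ steps. Afterwards use $\mu=b^2$, which replaces $b$ by at most $2b^2$ and multiplies $|S|$ by $\poly(b^{-1})$. Stop once $b\le\eps$. The values of $b$ decrease doubly exponentially, so this phase costs a factor $\poly(\eps^{-1})$. None of the choices depends on $\rho$.
\end{proof}

\section{Fixed vectors of subgroups of small index}
\label{app:fixed}

A nonabelian simple section of a group is a section of one of its composition factors. So Lemma~\ref{lem:fixed} follows from the statement below.

\begin{lemma-restatement}[Restatement of Lemma~\ref{lem:fixed}]
Let $V\ne0$ be a rational representation of a finite group $H$, of dimension at most $L$. Then a subgroup of index $L^{O(\log L)}$ fixes a nonzero vector. If $H$ has no section $\Alt(\nu)$, the index may be taken to be $L^{O_\nu(1)}$.
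\end{lemma-restatement}

We use two published bounds.
\begin{itemize}
\item A primitive permutation group of degree $m$ with no section $\Alt(\nu)$ has order at most $m^{c_\nu}$~\cite{BCP}. For solvable groups this is the P\'alfy--Wolf theorem~\cite{Wolf}, so the solvable case of Theorem~\ref{thm:poly} does not use the classification of finite simple groups.
\item If a simple group $T$ of Lie type of rank $s$ over $\mathbb F_q$ has a nontrivial complex projective representation of degree $d$, then $d\ge q^{\Omega(s)}$~\cite{LS}. As $|T|\le q^{O(s^2)}$, this gives $|T|\le d^{O(s)}$ and $s=O(\log d)$.
\end{itemize}

\begin{proof}
It suffices to find a subgroup of the stated index with a common eigenvector in $V\otimes\C$. Indeed, if the eigenvalue character has order $m$, its $\varphi(m)$ Galois conjugates all occur. So $\varphi(m)\le L$ and $m\le2L^2$. The kernel of the character fixes a nonzero vector of $V\otimes\C$, and hence one of $V$.

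An irreducible constituent of $V\otimes\C$ is induced from a primitive representation of a subgroup of index at most $L$. Passing to the image of that subgroup, we may assume that $H\le\GL_d(\C)$ is irreducible and primitive, with $2\le d\le L$.

We recall the standard structure of such groups; see, e.g.,~\cite{Collins}. Let $Z$ be the center, which consists of scalars, and let $F$ be the Fitting subgroup. Let $Q_1,\dots,Q_j$ be the components, with simple quotients $T_i$, and put $F^*=FQ_1\cdots Q_j$. Then $C_H(F^*)=Z$. An irreducible constituent of the restriction to $F^*$ is a tensor product of faithful irreducible representations of $F,Q_1,\dots,Q_j$, of degrees $d_0,d_1,\dots,d_j$. These satisfy
\[
|F:Z|=d_0^2\, ,\qquad d_i\ge2\ \ (i\ge1)\, ,\qquad d_0d_1\cdots d_j\le d\, ,\qquad |F^*:Z|=d_0^2\prod_i|T_i|\, .
\]
In particular $j\le\log d$.

Suppose first that $H$ has no section $\Alt(\nu)$. Each $T_i$ then has bounded order or bounded Lie rank. So $|T_i|\le d_i^{O(1)}$ and $|F^*:Z|\le d^{O(1)}$.

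Let $X$ be a chief factor of $H$ between $Z$ and $F^*$. If $X$ is abelian, then $X\rtimes H/C_H(X)$ acts faithfully and primitively on $X$. If $X$ is nonabelian, then $H/C_H(X)$ acts faithfully and primitively on the cosets of any maximal subgroup not containing its socle $X$, and the degree is at most $|X|$. In both cases $|H:C_H(X)|\le|X|^{c_\nu}$.

Intersect these centralizers along a chief series from $Z$ to $F^*$. The intersection stabilizes a normal series of $F^*$, so it is nilpotent modulo $C_H(F^*)=Z$. It is therefore nilpotent, and lies in $F$. Hence $|H:Z|\le|F^*:Z|^{c_\nu+1}\le d^{O(1)}$, and the subgroup $Z$ has a common eigenvector.

Now let $H$ be arbitrary. Call $T_i$ \emph{large} if it is $\Alt(a)$ with $a>C\log d_i$, where $C$ is a large absolute constant. Every other $T_i$ has order $d_i^{O(\log d_i)}$. We have $|\Out T_i|\le4$ for large $T_i$, and $|\Out T_i|\le|T_i|$ in general, since simple groups are $2$-generated.

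Conjugate elements have equal determinants, so an element of $F$ has at most $d$ conjugates in each coset of $Z$, and at most $d^3$ in all. Since $F$ is generated by $Z$ and at most $2\log d$ further elements, $|H:C_H(F)|\le d^{6\log d}$. The elements that centralize $F$ and induce an inner automorphism on every $Q_i$ form the subgroup $H_1=ZQ_1\cdots Q_j$. Therefore
\[
|H:H_1|\le d^{6\log d}\;j!\,\prod_i|\Out T_i|\le d^{O(\log d)}\, .
\]

Let $T_i=\Alt(a)$ be large. By Schur's theorem, faithful representations of its double cover have degree at least $2^{\lfloor(a-2)/2\rfloor}$, so $Q_i=\Alt(a)$. Also $a\le d_i+1$. The representation of $Q_i$ is a constituent of an irreducible representation of $\Sym(a)$ of degree at most $2d_i$.

From a Young diagram that is neither a row nor a column, there are at least two ways to remove two boxes in succession. Put $t=2\lceil\log d_i\rceil+4$. If no sequence of $t$ removals reached a row or a column, the degree would be at least $2^{t/2}>2d_i$. So by the branching rule $K_i=\Alt(a-t)$ has a nonzero fixed vector. If the restriction to $\Alt(a)$ has two constituents, they are exchanged by a transposition normalizing $K_i$, and both have such a vector. The index of $K_i$ in $Q_i$ is at most $a^t=d_i^{O(\log d_i)}$.

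Put $K_i=1$ for the remaining $i$. The subgroup $ZK_1\cdots K_j$ has a common eigenvector in the tensor product, and its index in $H_1$ is at most $\prod_i d_i^{O(\log d_i)}\le d^{O(\log d)}$.
\end{proof}

\end{document}
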